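\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\LN}{\mathbb L^{N+1}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\A}{\mathcal A}
\newcommand{\Cyl}{\mathcal C}
\newcommand{\Nul}{\mathcal N}
\newcommand{\Ball}{\mathcal B}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Div}{div}

\begin{document}

\title[A sharp curvature estimate in Lorentzian manifolds]{A sharp curvature estimate and $C^{1,1}$ regularity across light rays for hypersurfaces of prescribed mean curvature in Lorentzian manifolds}
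\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider achronal hypersurfaces of prescribed mean curvature in a smooth Lorentzian manifold of dimension $N+1\geq3$. They may contain light rays, along which the equation degenerates. We prove that if the mean curvature is H\"older continuous, then the second fundamental form is bounded by a constant times the tilt function. It follows that every variational solution is of class $C^{1,1}$, also across its light rays, and this regularity is optimal. We also prove a linear interior $W^{2,q}$ estimate for every $q>N$. The estimates require no gradient bound, no boundary condition and no sign condition on the ambient curvature. In particular, the Born-Infeld field of any system of point charges is locally Lipschitz away from the charges, with a bound independent of their strength.
\end{abstract}

\maketitle
\tableofcontents

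\section{Introduction}

The Lorentz-Minkowski space $\LN$ is $\R^{N+1}=\{(x,t)\}$ with the metric $\eta=|dx|^2-dt^2$. The graph of a function $u$ is spacelike where $|\nabla u|<1$, and it has mean curvature $\rho$ if
\begin{equation}\label{eq:BI}
-\Div\left(\frac{\nabla u}{\sqrt{1-|\nabla u|^2}}\right)=\rho .
\end{equation}
This is also the equation for the potential of a charge $\rho$ in Born-Infeld electrostatics. Its counterpart in a curved spacetime describes the maximal and constant mean curvature slices of general relativity \cite{B84,G}. Solutions are naturally found by maximizing the area plus a volume term. The maximizer is a priori only a Lipschitz achronal graph, and it may contain light rays.

For bounded $\rho$, Bartnik and Simon \cite{BS} proved that the light rays of a maximizer in $\LN$ run from boundary to boundary, and that the maximizer is regular and spacelike away from them. Bartnik \cite{B88} extended this to all spacetimes, for mean curvature of class $C^1$. Unbounded data have been studied more recently, starting with \cite{BDP,BI19,Haa}. Bonheure and Iacopetti \cite{BI} showed that the finite energy solution of \eqref{eq:BI} in $\R^N$ is strictly spacelike and of class $W^{2,q}_{\rm loc}$ if $\rho\in L^q\cap L^m$, with $q>N$ and $1\le m\le\frac{2N}{N+2}$. De Filippis and Mingione \cite{DM} reached the endpoint $L(N,1)$ for uniform spacelikeness, and found the sharp integrability under which light rays cannot end. Estimates in $W^{2,2}$ for rougher data, with finite energy or spacelike boundary values, are proved in \cite{BIMM,DM}, and in \cite{MM} for curved spacetimes.

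Apart from these $W^{2,2}$ bounds, second derivatives are estimated in two steps. One first keeps the tangent planes away from the light cone, and then applies the uniformly elliptic theory. The constants blow up as the hypersurface approaches a light ray. The behaviour near light rays is described in \cite[Section 1]{BIMM} as a mostly open problem, and we are not aware of a general result giving even the H\"older continuity of the gradient there.

In this paper we show that the first step is not needed. The second derivatives satisfy interior estimates which hold uniformly up to the light cone, in every spacetime. We use the following notation.
\begin{itemize}
\item $N\ge2$, $B_R$ is the Euclidean ball of $\R^N$ centred at $0$, $|\cdot|$ is the Euclidean norm, and $|\cdot|_{q,E}$ is the norm of $L^q(E)$.
\item A smooth metric $g$ on $\R^{N+1}$ is \emph{normalized} if $\|g-\eta\|_{C^4(\R^{N+1})}\le\eps_0$, where $\eps_0=\eps_0(N)$ is small. After a dilation, every smooth Lorentzian metric has this form near any given point.
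\item A Lipschitz function $u:B_1\to\R$ is \emph{weakly spacelike} if $\xi=dt-du$ satisfies $g^{-1}(\xi,\xi)\le0$ a.e. on its graph $\Sigma$. Equivalently, $\Sigma$ is achronal in $B_1\times\R$. We identify functions on $\Sigma$ with functions on $B_1$, and set
\[
v:=\sqrt{-g^{-1}(\xi,\xi)},\qquad\text{so that } v=\sqrt{1-|\nabla u|^2}\ \text{ in }\LN .
\]
\item The \emph{tilt} of a future unit timelike vector $n$ is $\nu(n):=-g(n,\partial_t)$. A spacelike graph has future unit normal $n$, tilt $\nu=1/v$, second fundamental form $\II$ and mean curvature $H=-\operatorname{tr}\II$. The sign agrees with \eqref{eq:BI}, and $\|\II\|$ is the norm in the induced metric.
\end{itemize}

\begin{definition}\label{def:visc}
Let $f\ge0$ be continuous. A weakly spacelike graph $\Sigma$ satisfies $|H|\le f\nu$ \emph{in the viscosity sense} if the following holds for every spacelike $C^2$ hypersurface $S$ and every $P\in S\cap\Sigma$. If $S$ touches $\Sigma$ at $P$ from the future, then $H_S\le f\nu_S$ at $P$. If it touches from the past, then $H_S\ge-f\nu_S$ at $P$. Viscosity solutions of $H=h+g(Z,n)$, for a continuous function $h$ and a continuous vector field $Z$ along $\Sigma$, are defined in the same way.
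\end{definition}

Only spacelike hypersurfaces are used as tests. Classical solutions are viscosity solutions, and so are variational ones (Lemma \ref{lem:var}). A related notion, based on support hypersurfaces, is used in \cite{AGH}.

\begin{theorem}\label{thm:C11}
Let $g$ be normalized and $\alpha\in(0,1)$. Let $u:B_1\to\R$ be a weakly spacelike viscosity solution of $H=h+g(Z,n)$, with $h,Z\in C^{0,\alpha}(B_1)$. Then $u\in C^{1,1}_{\rm loc}(B_1)$, $v$ is locally Lipschitz, and
\begin{equation}\label{eq:C11}
|D^2u|+|\nabla v|\le C\Lambda\quad\text{a.e. in }B_{1/2},\qquad \|\II\|\le C\Lambda\,\nu\quad\text{in }B_{1/2}\cap\{v>0\},
\end{equation}
where $\Lambda=1+\|h\|_{C^{0,\alpha}(B_1)}+\|Z\|_{C^{0,\alpha}(B_1)}$ and $C$ depends only on $N$ and $\alpha$.
\end{theorem}

The theorem is sharp already for area maximizing graphs in $\LN$. In Example \ref{ex} the graph is spacelike almost everywhere, but $u\notin C^2$, $v\notin C^1$, and $\|\II\|$ is comparable to $\nu$ near the light rays. Our second result is the corresponding Calder\'on-Zygmund estimate.

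\begin{theorem}\label{thm:W2q}
Let $g$ be normalized, let $f\ge0$ be continuous in $B_1$, and let $u:B_1\to\R$ be weakly spacelike with $|H|\le f\nu$ in the viscosity sense. Then:
\begin{itemize}
\item[(i)] $u\in C^1(B_1)$, and the part of the graph lying over $\Nul:=\{v=0\}$ is a disjoint union of null geodesics without endpoints in $B_1\times\R$;
\item[(ii)] for every $q\in(N,\infty)$ we have $u\in W^{2,q}_{\rm loc}(B_1)$, $v\in W^{1,q}_{\rm loc}(B_1)$ and
\begin{equation}\label{eq:W2q}
|D^2u|_{q,B_{1/2}}+|\nabla v|_{q,B_{1/2}}+\big|\,v\|\II\|\,\big|_{q,B_{1/2}\setminus\Nul}\le C(N,q)\left(1+|f|_{q,B_1}\right).
\end{equation}
\end{itemize}
\end{theorem}

Every spacelike $C^2$ graph satisfies the hypothesis with $f=v|H|$. Hence a bounded sequence of such graphs, with $vH$ bounded in $L^q$, is locally precompact in $C^1$ even if it becomes null. In particular, it cannot converge to a hypersurface with a crease.

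Now let $(\mathcal V,g)$ be any smooth time-oriented Lorentzian manifold, and let $h$ be a locally bounded Borel function on $\mathcal V$. We call a hypersurface \emph{variational for $h$} if each of its points has a coordinate neighbourhood, with $\partial_t$ future timelike, in which it is a weakly spacelike graph maximizing
\begin{equation}\label{eq:func}
\operatorname{Area}(\operatorname{graph}u)+\int\!\!\int_0^{u(x)}h\sqrt{|\det g|}\,dt\,dx
\end{equation}
among the weakly spacelike graphs which agree with it outside a compact set.

\begin{corollary}\label{cor:var}
A variational hypersurface for $h$ is of class $W^{2,q}_{\rm loc}$ for every $q<\infty$. It is spacelike outside a closed union of null geodesics, which have no endpoints in the hypersurface. If $h$ is locally H\"older continuous, the hypersurface is locally of class $C^{1,1}$.
\end{corollary}

This improves Bartnik's theorem in two ways. It gives the optimal regularity on the whole hypersurface, singular set included. It also lowers the assumption $h\in C^1$ to local boundedness, a problem raised in the introduction of \cite{B88} and recalled in \cite{MM}.

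Finally we return to \eqref{eq:BI}. A weakly spacelike function in an open set $\Omega\subset\R^N$ is a \emph{local minimizer} of the Born-Infeld energy $\int(1-\sqrt{1-|\nabla u|^2}-\rho u)\,dx$ if no weakly spacelike perturbation with compact support in $\Omega$ decreases this energy.

\begin{theorem}\label{thm:BI}
Let $u$ be a local minimizer in $\Omega$, with $\rho\in L^q_{\rm loc}(\Omega)$ and $N<q<\infty$. Then $u\in W^{2,q}_{\rm loc}(\Omega)$, the set $\{|\nabla u|=1\}$ is a union of light rays without endpoints in $\Omega$, and
\begin{equation}\label{eq:BIest}
|D^2u|_{q,B_{R/2}(x_0)}+|\nabla v|_{q,B_{R/2}(x_0)}\le C(N,q)\left(R^{\frac Nq-1}+|v\rho|_{q,B_R(x_0)}\right)
\end{equation}
whenever $B_R(x_0)\Subset\Omega$. If $\rho$ is locally H\"older continuous, then $u\in C^{1,1}_{\rm loc}(\Omega)$. If $\rho=0$, then
\begin{equation}\label{eq:univ}
|D^2u(x)|\le\frac{C(N)}{\dist(x,\partial\Omega)}\qquad\text{for a.e. }x\in\Omega .
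\end{equation}
\end{theorem}

For point charges, \eqref{eq:univ} applies in the complement of the charges, whatever their signs and sizes, and whether or not light segments join them. If $\Omega=\R^N$ and $u$ is bounded, there are no light rays, so $u$ is strictly spacelike and of class $C^{1,1-N/q}_{\rm loc}$. This covers the case $\rho\in L^q_{\rm loc}(\R^N)$ left open in \cite{BI}. The fact that light rays cannot end for such $\rho$ is already contained in \cite{DM}.

Our strategy is to observe the hypersurface from its own rest frame. For an observer with tilt $\nu$, the ambient curvature has size at most $\nu^2$, so spacetime looks flat at the scale $\delta/\nu$ if $\delta$ is small. This is the scaling behind Penrose's plane wave limit \cite{P}. At that scale the Bernstein theorem of Cheng and Yau, in the form due to Bartnik, forces the hypersurface to be close to a hyperplane. The slope of this hyperplane defines a vector field on the hyperbolic space of observers at a given point. If the field has a zero, a small perturbation argument in the spirit of Savin \cite{S} shows that the point is spacelike, with $\|\II\|\le C\nu/\delta$. If it has none, Brouwer's theorem produces a light ray through the point. We never differentiate the equation and use no monotonicity formula.

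The paper is organized as follows. Section \ref{sec:prel} collects preliminary facts. Section \ref{sec:boost} constructs the coordinates adapted to an observer, and Section \ref{sec:flat} contains the regularity theory in these coordinates. Theorem \ref{thm:C11} is proved in Section \ref{sec:C11}, and the proof of Theorem \ref{thm:W2q} is completed in Section \ref{sec:W2q}. Section \ref{sec:BI} contains the proof of Theorem \ref{thm:BI} and the example.

\section{Preliminaries on the geometry of achronal hypersurfaces}\label{sec:prel}

Let $g$ be normalized. We write $a\simeq b$ if $a/b$ lies between two positive constants depending only on $N$. Weakly spacelike functions are $2$-Lipschitz, and future unit timelike vectors satisfy $\nu(n)\ge\frac12$ and $|n|\simeq\nu(n)$.

On a spacelike graph put $X_i=\partial_i+u_i\partial_t$ and $\gamma_{ij}=g(X_i,X_j)$. If $\Gamma$ denotes the Christoffel symbols of $g$, then
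\begin{equation}\label{eq:II}
dA=v\sqrt{|\det g|}\,dx,\qquad \II_{ij}=\nu\big(u_{ij}+\xi(\Gamma(X_i,X_j))\big),\qquad H=-\gamma^{ij}\II_{ij}.
\end{equation}
Moreover $X_i\nu=-\II(X_i,\partial_t^\top)-g(n,\Gamma(X_i,\partial_t))$, where the tangential part $\partial_t^\top$ has length at most $\nu$. Since $\gamma_{ii}\le C$, we obtain
\begin{equation}\label{eq:D2u}
|D^2u|+|\nabla v|\le C(N)\big(1+v\|\II\|\big).
\end{equation}
These formulas hold a.e. if $u\in W^{2,p}_{\rm loc}$ with $p>N$. Such a function has a second order Taylor expansion at almost every point. Therefore, where it is spacelike, the viscosity inequalities hold a.e. in the pointwise sense.

\begin{lemma}\label{lem:causal}
Let $\Sigma$ be a weakly spacelike graph over $B_1$.
\begin{itemize}
\item[(i)] A null geodesic segment in $B_1\times\R$ with both endpoints on $\Sigma$ is contained in $\Sigma$.
\item[(ii)] Let $P=(x_0,u(x_0))$ be an interior point of a null geodesic contained in $\Sigma$, with tangent vector $L$ at $P$. Then $u$ is differentiable at $x_0$ and $T_P\Sigma=L^\perp$. If $x_0\in B_{3/4}$ and the geodesic has no endpoint in $B_1\times\R$, then
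\begin{equation}\label{eq:quad}
|u(x)-u(x_0)-\nabla u(x_0)\cdot(x-x_0)|\le C(N)|x-x_0|^2\qquad\text{for all }x\in B_1 .
\end{equation}
\end{itemize}
\end{lemma}

\begin{proof}
By achronality, the causal future of a point of $\Sigma$ lies in $\{t\ge u\}$, and its causal past lies in $\{t\le u\}$. This gives (i). For (ii), take points $P_-$ and $P_+$ on the geodesic shortly before and after $P$. Then $\Sigma$ lies below the future light cone of $P_-$ and above the past light cone of $P_+$. Near $P$ both cones are smooth graphs, with tangent plane $L^\perp$ at $P$ by the Gauss lemma. Under the last assumption we can take $|P_\pm-P|=\frac1{20}$. The two graphs then have uniform $C^2$ bounds in a ball of fixed radius about $x_0$. Outside that ball, \eqref{eq:quad} follows from the Lipschitz bound.
\end{proof}

The next lemma is the usual calibration argument.

\begin{lemma}\label{lem:var}
Let $\Sigma$ be variational for $h$. If a spacelike $C^2$ hypersurface $S$ touches $\Sigma$ at $P$ from the future, then $H_S(P)\le\limsup_{Q\to P}h(Q)$. If it touches from the past, then $H_S(P)\ge\liminf_{Q\to P}h(Q)$.
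\end{lemma}

\begin{proof}
By symmetry we consider only the first case. Let $S$ be the graph of $\varphi\ge u$, let $P=(x_0,u(x_0))$, and suppose that the inequality fails. Adding $|x-x_0|^4$ to $\varphi$, we may assume that the contact is strict. The future unit normals to the vertical translates of $S$ form a $C^1$ vector field $n$, and $-\Div_g n>h$ near $P$.

For small $s>0$, the set $U=\{u>\varphi-s\}$ is a small neighbourhood of $x_0$. Let $W=\{\varphi-s<t<u\}$. The reverse Cauchy-Schwarz inequality gives $v\le\xi(n)$ a.e. on $\Sigma$. Hence, by the divergence theorem,
\[
\operatorname{Area}(u;U)\le\operatorname{Area}(\varphi-s;U)+\int_W\Div_g n\,dV_g<\operatorname{Area}(\varphi-s;U)-\int_Wh\,dV_g .
\]
So $\min\{u,\varphi-s\}$ gives a larger value to \eqref{eq:func} than $u$ does, a contradiction.
\end{proof}

We shall use two classical results on the area $\int\sqrt{1-|\nabla u|^2}\,dx$ in $\LN$. The first is due to Bartnik and Simon \cite[Theorem 4.1]{BS}. The second is Bartnik's extension of the theorem of Cheng and Yau \cite{CY}; see \cite[Theorem F]{E}.

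\begin{theorem}\label{thm:classical}
{\rm(i)} Let $B$ be a ball and let $\psi$ have Lipschitz constant less than $1$ on $\overline B$. The maximizer of the area among $1$-Lipschitz functions equal to $\psi$ on $\partial B$ is smooth and spacelike in $B$, and it solves \eqref{eq:BI} with $\rho=0$.

{\rm(ii)} A $1$-Lipschitz function on $\R^N$ which maximizes the area in every ball, for its own boundary values, is affine.
\end{theorem}

\section{Boosted normal coordinates}\label{sec:boost}

Let $g$ be normalized and let $\Cyl:=\overline{B_1}\times[-2,2]$, with coordinates $Y=(y,\tau)$. Given a point $P$, a future unit timelike vector $n$ at $P$ and $r>0$, complete $E_{N+1}=n$ to an orthonormal basis $(E_a)$. The \emph{chart} $(P,n,r)$ is the map
\[
\Psi(Y):=\exp_P(rY^aE_a),\quad Y\in\Cyl,\qquad\text{with the metric }\ \tilde g:=r^{-2}\Psi^*g .
\]
The choice of $E_1,\dots,E_N$ only serves to identify $n^\perp$ with $\R^N$. The \emph{relative tilt} of a future unit timelike vector $n'$ at $\Psi(Y)$ is its tilt computed in the chart, namely $\tilde\nu(n'):=-g(n',r^{-1}\partial_\tau\Psi)$.

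Normal coordinates attached to an observer are studied in \cite{CL}. Here we need their precise dependence on the tilt.

\begin{lemma}\label{lem:chart}
There are $c_0,C>0$, depending only on $N$, such that the following holds if $\delta:=r\nu(n)\le c_0$.
\begin{itemize}
\item[(i)] $\Psi$ is an embedding, its image has diameter less than $\frac1{100}$, and
\[
|D\Psi|+|D^2\Psi|\le C\delta,\qquad\tilde g(0)=\eta,\qquad\|\tilde g-\eta\|_{C^2(\Cyl)}\le C\delta^2\le\eps_0 .
\]
\item[(ii)] Let $n'$ be a future unit timelike vector at $Q\in\Psi(\Cyl)$ with $\tilde\nu(n')\le M$. Then
\[
(CM)^{-1}\nu(n)\le\nu(n')\le CM\nu(n).
\]
Moreover $P=\exp_QV$, where the components of $V$ in an orthonormal basis containing $n'$ are bounded by $CMr$.
\item[(iii)] Let $\Sigma$ be a weakly spacelike graph over $B_1$, and let $P\in\Sigma$ lie over $B_{4/5}$. Then $\Psi^{-1}(\Sigma)$ is the graph of a function $\tilde u$ on $\overline{B_1}$ which is weakly spacelike for $\tilde g$, and $\tilde u(0)=0$. The area of $\Sigma\cap\Psi(\Cyl)$ is at most $Cr^N$.
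\end{itemize}
\end{lemma}

\begin{proof}
(i) Fix an orthonormal basis $(e_a)$ at $P$ with $e_{N+1}$ a positive multiple of $\partial_t$. The map $X\mapsto\exp_P(X^ae_a)$ embeds $\{|X|\le1\}$ with uniform $C^3$ bounds. Extend $(e_a)$ by parallel transport along the radial geodesics. Let $\theta^a$, $\omega_{ab}$ and $\Omega_{ab}=\frac12\Omega_{abcd}\,dX^c\wedge dX^d$ be the dual coframe, the connection forms and the curvature forms. Indices are lowered with $\eta$.

The radial field $\mathcal E=X^c\partial_c$ satisfies $\theta^a(\mathcal E)=X^a$ and $\omega_{ab}(\mathcal E)=0$. As in Cartan's classical computation (see \cite[Appendix II]{ABP}), the structure equations give
\[
\mathcal L_{\mathcal E}\,\omega_{ab}=\iota_{\mathcal E}\Omega_{ab},\qquad \mathcal L_{\mathcal E}\,\theta_a=dX_a+X^b\omega_{ab}.
\]
The coefficients of any smooth $1$-form $\beta$ satisfy $\beta_d(X)=\int_0^1(\mathcal L_{\mathcal E}\beta)_d(sX)\,ds$. Applying this twice, we get
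\[
\theta_a=dX_a+K_{abcd}(X)X^bX^c\,dX^d,\qquad K_{abcd}(X):=\int_0^1\!\!\int_0^1 s_1^2s_2\,\Omega_{abcd}(s_1s_2X)\,ds_1\,ds_2 .
\]
The tensor $K$ is bounded in $C^2$, and it is antisymmetric both in $(a,b)$ and in $(c,d)$.

Write $E_a=\mathsf B^b_ae_b$. The Lorentz matrix $\mathsf B$ has singular values $\lambda,1,\dots,1,\lambda^{-1}$, where $1\le\lambda\simeq\nu(n)$. Only one of them can exceed $1$, so $\mathsf B$ acts on bivectors with norm $\lambda$. Because of the two antisymmetries, pulling back $K$ by $\mathsf B$ therefore multiplies its norm by at most $C\lambda^2$.

In the coordinates $Y$ we have $X=r\mathsf BY$ and $\tilde g=\eta_{ab}\tilde\theta^a\tilde\theta^b$, where $\tilde\theta=r^{-1}\mathsf B^{-1}\theta$. Thus
\[
\tilde\theta_a=dY_a+r^2(\mathsf B^*K)_{abcd}(r\mathsf BY)\,Y^bY^c\,dY^d .
\]
Since $r\lambda\simeq\delta$, the last term is $O(\delta^2)$ in $C^2(\Cyl)$. The bounds on $\Psi$ follow from $|r\mathsf B|\le C\delta$.

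(ii) Let $E_a'$ be the parallel translate of $E_a$ to $Q=\Psi(Y)$. This frame is dual to $r\tilde\theta^a$, so $-g(n',E'_{N+1})\simeq\tilde\nu(n')\le M$. Parallel transport along the radial geodesic changes Euclidean norms by a bounded factor, so $\nu(E'_{N+1})\simeq\nu(n)$. The first assertion now follows from the triangle inequality in the hyperbolic space of future unit timelike vectors at $Q$. For the second, take $V=-rY^aE_a'$.

(iii) If $|y|\le1$, the points $(y,2)$ and $(y,-2)$ lie in the chronological future and past of the origin, respectively. Their images are therefore above and below $\Sigma$. The timelike curve $\tau\mapsto\Psi(y,\tau)$ then meets $\Sigma$, and it does so only once by achronality. The resulting graph is achronal for $\tilde g$, and the area bound follows from \eqref{eq:II}.
\end{proof}

\section{Flatness and regularity in a chart}\label{sec:flat}

In this section $p>N$ is fixed. We consider a metric $\tilde g$ on $\Cyl$ with $\tilde g(0)=\eta$ and $\|\tilde g-\eta\|_{C^2}\le\eps_0$, and a weakly spacelike function $\tilde u$ on $\overline{B_1}$ with $\tilde u(0)=0$. For $M\ge2$ we introduce the following condition.
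\begin{itemize}
\item[$(H_M)$] There is a continuous $F\ge0$ on $\overline{B_1}$ with $|F|_{p,B_1}\le1$ and with this property: a spacelike $C^2$ graph which touches $\tilde u$ from above (below) at a point of $B_1$, and has tilt at most $M$ there, satisfies $H\le F$ (respectively $H\ge-F$) at that point.
\end{itemize}
Let $u_r(y):=\tilde u(ry)/r$, and dilate the metric accordingly. By \eqref{eq:II}, a spacelike graph $\varphi$ touching $u_r$ at $y$ has
\[
-H=\A_r(y,\nabla\varphi):D^2\varphi+b_r(y,\nabla\varphi)
\]
at that point. Here the metric is evaluated at $(y,u_r(y))$, so the coefficients $\A_r(y,\zeta)$ and $b_r(y,\zeta)$ are locally Lipschitz. As $r\to0$,
\begin{equation}\label{eq:coef}
\A_r(y,\zeta)\to\A_0(\zeta):=\frac{\mathbb I}{(1-|\zeta|^2)^{1/2}}+\frac{\zeta\otimes\zeta}{(1-|\zeta|^2)^{3/2}},\qquad b_r(y,\zeta)\to0 ,
\end{equation}
locally uniformly in $\R^N\times B_1$, and uniformly with respect to $\tilde g$ and $\tilde u$. The function $F$ becomes $F_r(y)=rF(ry)$, and
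\begin{equation}\label{eq:Fr}
|F_r|_{p,B_{1/r}}\le r^{1-N/p}.
\end{equation}

We begin with an existence lemma which will provide our test functions.

\begin{lemma}\label{lem:solve}
Let $\A_*$ be a positive definite symmetric matrix. There is $\vartheta=\vartheta(N,p,\A_*)\in(0,1)$ with the following property. Let $B$ be a ball, and let $\A(y,s,\zeta)$ and $b(y,s,\zeta)$ be Lipschitz on $\overline B\times\R\times\R^N$, with $\A$ symmetric, $|\A-\A_*|\le\vartheta$ and $|b(y,s,\zeta)|\le F(y)$. Then the problem
\[
\A(y,z,\nabla z):D^2z=b(y,z,\nabla z)\ \text{ in }B,\qquad z=0\ \text{ on }\partial B,
\]
has a solution $z\in C^2(\overline B)$ with $\|z\|_{W^{2,p}(B)}+\|z\|_{C^1(\overline B)}\le C(N,p,\A_*,B)\,|F|_{p,B}$.
\end{lemma}

\begin{proof}
For functions vanishing on $\partial B$ we have $|D^2z|_{p,B}\le C|\A_*:D^2z|_{p,B}$, with a constant independent of the ball \cite[Lemma 9.17]{GT}. If $\vartheta$ is small, the same inequality holds, with constant $2C$, for all coefficients within distance $\vartheta$ of $\A_*$.

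Fix $0<\beta<1-N/p$. If we freeze $\A$ and $b$ at a function in $C^{1,\beta}(\overline B)$, the linear problem has a unique solution in $C^{2,\beta}(\overline B)$ \cite[Theorem 6.14]{GT}, and this solution satisfies the stated bound. By the inequality above, the resulting map of $C^{1,\beta}(\overline B)$ into itself is continuous and has precompact image. Schauder's theorem gives a fixed point.
\end{proof}

We denote by $\pi_\kappa$ the nearest point projection of $\R^N$ onto $\overline{B_\kappa}$.

\begin{lemma}\label{lem:flat}
For every $\eps>0$ there are $M\ge2$ and $\sigma\in(0,1)$, depending only on $N,p,\eps$, with the following property. If $(H_M)$ holds and $0<r\le\sigma$, then there is $a\in\R^N$ such that $|u_r(y)-a\cdot y|\le\eps$ in $\overline{B_1}$.
\end{lemma}

\begin{proof}
Otherwise there are counterexamples with $M_k\to\infty$ and $r_k\to0$. Write $u_k,\A_k,b_k,F_k$ for the dilated objects. Along a subsequence, $u_k$ converges locally uniformly to a $1$-Lipschitz function $U$ on $\R^N$ which vanishes at $0$ and is not linear.

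We claim that if $\varphi\in C^2$, $|\nabla\varphi(y_0)|<1$ and $U-\varphi$ has a local maximum at $y_0$, then
\begin{equation}\label{eq:sub}
\A_0(\nabla\varphi):D^2\varphi\ge0\quad\text{at }y_0 .
\end{equation}
Suppose not. We may assume that the maximum is strict. Put $\A_*=\A_0(\nabla\varphi(y_0))$. By \eqref{eq:coef} there are a small ball $B$ about $y_0$ and $\kappa>0$ such that $\max_{\overline B}|\nabla\varphi|+\kappa<1$ and
\[
|\A_k(y,\nabla\varphi+\zeta)-\A_*|\le\vartheta,\qquad \A_k(y,\nabla\varphi+\zeta):D^2\varphi+b_k(y,\nabla\varphi+\zeta)<0
\]
for $y\in\overline B$, $|\zeta|\le\kappa$ and large $k$. By \eqref{eq:Fr} there are Lipschitz functions $\hat F_k\ge F_k$ with $|\hat F_k|_{p,B}\to0$. Lemma \ref{lem:solve} gives solutions of
\[
\A_k\big(y,\nabla\varphi+\pi_\kappa(\nabla z_k)\big):D^2z_k=-\hat F_k\quad\text{in }B,
\]
with $z_k\to0$ in $C^1(\overline B)$. For large $k$ the projection can be omitted, and a vertical translate of $\varphi+z_k$ touches $u_k$ from above at a point of $B$. There its tilt is at most $M_k$ and its mean curvature is larger than $F_k$. This contradicts $(H_{M_k})$ and proves \eqref{eq:sub}. In the same way, the reverse inequality holds at local minima.

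Now let $B$ be any ball, and let $U_j$ be the maximizer in $B$ with boundary values $(1-\frac1j)U$. It is smooth and spacelike by Theorem \ref{thm:classical}(i). In each smaller concentric ball, the function $\varphi=U_j-se^{\lambda y_1}$ is spacelike and satisfies $\A_0(\nabla\varphi):D^2\varphi<0$, provided $\lambda$ is large and then $s>0$ is small. Indeed, the linearized operator at $U_j$ is uniformly elliptic there and has no zero order term. By \eqref{eq:sub}, $U-\varphi$ has no interior maximum. Letting $s\to0$ and exhausting $B$, we see that $U-U_j$ attains its maximum on $\partial B$. The same holds for the minimum, so $U_j\to U$ uniformly.

If $\psi$ is $1$-Lipschitz and equals $U$ on $\partial B$, then
\[
\operatorname{Area}(\psi;B)\le\operatorname{Area}\big((1-\tfrac1j)\psi;B\big)\le\operatorname{Area}(U_j;B).
\]
The area is upper semicontinuous by concavity, so $U$ maximizes the area in $B$. By Theorem \ref{thm:classical}(ii), $U$ is affine. This is a contradiction.
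\end{proof}

The next lemma is a variant of Savin's small perturbation theorem \cite{S}. For quasilinear operators close to the Laplacian it has a short proof by penalization.

\begin{lemma}\label{lem:eps}
Let $\vartheta=\vartheta(N,p,\mathbb I)$ and $\kappa>0$. Let $\A(y,\zeta)$ be symmetric and Lipschitz on $\overline{B_1}\times\overline{B_\kappa}$, with $|\A-\mathbb I|\le\vartheta$. Let $w$ be Lipschitz and $F\ge0$ be continuous on $\overline{B_1}$. Assume that, for $\varphi\in C^2$ and $y\in B_1$ with $|\nabla\varphi(y)|\le\kappa$,
\begin{align*}
\A(y,\nabla\varphi):D^2\varphi&\ge-F\quad\text{at $y$, if $w-\varphi$ has a local maximum at }y,\\
\A(y,\nabla\varphi):D^2\varphi&\le F\quad\text{at $y$, if $w-\varphi$ has a local minimum at }y .
\end{align*}
There is $C=C(N,p)$ such that, if $E:=|w|_{\infty,B_1}+|F|_{p,B_1}\le\kappa/C$, then $\|w\|_{W^{2,p}(B_{1/2})}\le CE$.
\end{lemma}

\begin{proof}
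We may assume $E>0$. Take a smooth $\psi\ge0$ with $\psi=0$ in $B_{1/2}$, $\psi=E$ on $\partial B_1$ and $\|\psi\|_{C^2}\le CE$. Take a Lipschitz function $\hat F>F+(\sqrt N+1)|D^2\psi|$ with $|\hat F|_{p,B_1}\le CE$. Set $\beta_j(s)=\max\{-1,\min\{1,js\}\}$. By Lemma \ref{lem:solve}, there is a solution $z_j$ of
\[
\A\Big(y,\pi_\kappa\big(\nabla z+\beta_j(w-z)\nabla\psi\big)\Big):D^2z=-\beta_j(w-z)\hat F\ \text{ in }B_1,\qquad z=0\ \text{ on }\partial B_1,
\]
with $\|z_j\|_{W^{2,p}}+\|z_j\|_{C^1}\le CE$ uniformly in $j$. If $E/\kappa$ is small, then $|\nabla z_j|+|\nabla\psi|\le\kappa$ and the projection can be omitted.

Suppose that the maximum of $w-z_j-\psi$ exceeds $1/j$. It is then attained at an interior point, where $\beta_j(w-z_j)=1$. At that point $\varphi=z_j+\psi$ satisfies
\[
\A(y,\nabla\varphi):D^2\varphi=-\hat F+\A(y,\nabla\varphi):D^2\psi<-F,
\]
contrary to the assumption. Testing with $z_j-\psi$ shows likewise that $w-z_j+\psi\ge-1/j$. Hence $|w-z_j|\le1/j$ in $B_{1/2}$, and the conclusion follows as $j\to\infty$.
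\end{proof}

\begin{proposition}\label{prop:local}
For every $\eps\in(0,\frac12)$ there are $M\ge2$ and $\sigma\in(0,1)$, depending only on $N,p,\eps$, with the following property. Assume $(H_M)$, and let $a_*\cdot y$ be the orthogonal projection of $u_\sigma$ onto the linear functions in $L^2(B_1)$. Then:
\begin{itemize}
\item[(i)] $|u_\sigma(y)-a_*\cdot y|\le\eps$ in $\overline{B_1}$;
\item[(ii)] if $a_*=0$, or if $\tilde u$ is differentiable at $0$ with $\nabla\tilde u(0)=0$, then
\[
\|u_{\sigma/2}\|_{W^{2,p}(B_1)}+\|u_{\sigma/2}\|_{C^1(\overline{B_1})}\le\eps .
\]
\end{itemize}
\end{proposition}

\begin{proof}
Fix $\kappa\in(0,\frac14)$ such that $|\A_0(\zeta)-\mathbb I|\le\vartheta/2$ for $|\zeta|\le2\kappa$. Let $\eps'$ be small compared with $\eps$ and $\kappa$. Take $M$ and $\sigma$ from Lemma \ref{lem:flat} for $\eps'$, and let $a_r$ be a slope given by that lemma at the scale $r$. Then $|a_*-a_\sigma|\le C\eps'$, which proves (i).

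By \eqref{eq:coef} and \eqref{eq:Fr}, we can choose $\sigma$ so small that
\[
|\A_r-\mathbb I|\le\vartheta\ \text{ and }\ |b_r|\le\eps'\ \text{ on }\overline{B_1}\times\overline{B_{2\kappa}},\qquad |F_r|_{p,B_1}\le\eps'
\]
for all $r\le\sigma$. Planes of slope at most $2\kappa$ have tilt at most $2$. So Lemma \ref{lem:eps} applies to $u_r-a_r\cdot y$ whenever $|a_r|\le\kappa$, and it gives
\begin{equation}\label{eq:improve}
\|u_r-a_r\cdot y\|_{W^{2,p}(B_{1/2})}+\|u_r-a_r\cdot y\|_{C^1(\overline{B_{1/2}})}\le C\eps' .
\end{equation}
To prove (ii), it therefore suffices to show that $|a_\sigma|\le C\eps'$. This is clear if $a_*=0$.

If $\nabla\tilde u(0)=0$, the continuous function $m(r)=|u_r|_{\infty,B_1}$ tends to $0$ as $r\to0$. Whenever $r\le\sigma$ and $m(r)\le\kappa/2$, we have $|a_r|\le\kappa$. Evaluating the gradient in \eqref{eq:improve} at the origin then gives $|a_r|\le C\eps'$, and so $m(r)\le C\eps'\le\kappa/4$. By continuity these inequalities hold for all $r\in(0,\sigma]$.
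\end{proof}

\section{Proof of the curvature estimate \eqref{eq:C11}}\label{sec:C11}

Let $u$, $f$ and $\Sigma=\operatorname{graph}u$ be as in Theorem \ref{thm:W2q}. Fix $p>N$ and a small $\eps>0$, and let $M,\sigma$ be given by Proposition \ref{prop:local}. Choose $c_1\le c_0$ so small that $\|\tilde g-\eta\|_{C^2}\le\eps$ whenever $r\nu(n)\le c_1$. A chart $(P,n,r)$, centred at a point of $\Sigma$ over $B_{4/5}$, is called \emph{flat} if
\[
r\nu(n)\le c_1\qquad\text{and}\qquad\|\tilde u\|_{W^{2,p}(B_1)}+\|\tilde u\|_{C^1(\overline{B_1})}\le\eps .
\]
In a flat chart $\Sigma$ is spacelike with relative tilt at most $2$. Hence $\nu\simeq\nu(n)$ there, by Lemma \ref{lem:chart}(ii). Note that the function $u_s$ of Section \ref{sec:flat} describes $\Sigma$ in the chart $(P,n,sr)$.

Let $\Sigma_+$ be the set of points of $\Sigma$ at which $u$ is differentiable with $v>0$, and let $\Sigma_0=\Sigma\setminus\Sigma_+$. Magnifying a small ball to unit size keeps the metric normalized. So each qualitative statement proved below over $B_{3/4}$ holds over all of $B_1$.

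\begin{proof}[Proof of Theorem \ref{thm:C11} and of Theorem \ref{thm:W2q}(i)]
Let $\Lambda_0\ge1$ be an upper bound for $f$ in $B_{7/8}$.

\medskip
\textbf{Step 1:} \emph{there is $c_2=c_2(N,p,\eps)>0$ such that, with $\delta=c_2/\Lambda_0$, the chart
\begin{equation}\label{eq:restchart}
\Big(P,\ n(P),\ \frac{\sigma\delta}{2\nu(P)}\Big)
\end{equation}
is flat for every $P\in\Sigma_+$ over $B_{4/5}$.}

Consider any chart $(P,n,r)$ with $P\in\Sigma$ over $B_{4/5}$ and $r\nu(n)=\delta$. A test hypersurface with relative tilt at most $M$ has tilt at most $CM\nu(n)$. Mean curvatures are multiplied by $r$ in the chart. Hence $(H_M)$ holds with the constant function $F=CMc_2$, provided $c_2\le c_1$ is small. If $P\in\Sigma_+$ and $n=n(P)$, then $\nabla\tilde u(0)=0$, and Proposition \ref{prop:local}(ii) proves the step.

In particular $\Sigma_+$ is open, and $u$ is of class $W^{2,p}_{\rm loc}$ on its projection.

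\medskip
\textbf{Step 2:} \emph{every $P\in\Sigma_0$ is an interior point of a null geodesic contained in $\Sigma$.}

Let $T$ be the unit vector in the direction of $\partial_t$. Let $\mathbb H_P$ be the hyperbolic space of future unit timelike vectors at $P$, so that $T_n\mathbb H_P=n^\perp$. If $n=T\cosh\chi+\omega\sinh\chi$, with $\chi>0$ and $\omega\perp T$ a unit vector, put
\[
e(n):=T\sinh\chi+\omega\cosh\chi .
\]
This is the outer unit normal at $n$ to the geodesic sphere of $\mathbb H_P$ centred at $T$.

\smallskip
\emph{Claim.} Let $P_j\in\Sigma$ converge to a point $P$ over $B_{3/4}$. Let $n_j\in\mathbb H_{P_j}$ satisfy $\nu(n_j)\to\infty$ and $n_j/\nu(n_j)\to L$. Suppose that for a fixed $\delta'\in(0,c_0]$, in the charts $(P_j,n_j,\delta'/\nu(n_j))$,
\begin{equation}\label{eq:outward}
\tilde u_j(e(n_j))\ge-\tfrac12,\qquad\tilde u_j(-e(n_j))\le\tfrac12 .
\end{equation}
Then $L$ is a nonzero null vector, and $\exp_P(sL)\in\Sigma$ for $|s|\le\delta'/2$.

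\smallskip
Indeed, $g(L,L)=0$ and $g(L,\partial_t)=-1$. Since $e(n_j)-n_j\to0$, also $e(n_j)/\nu(n_j)\to L$. The points
\[
\exp_{P_j}\Big(\frac{\delta'}{\nu(n_j)}\big(\pm e(n_j)+\tilde u_j(\pm e(n_j))\,n_j\big)\Big)\in\Sigma
\]
therefore converge, along a subsequence, to $\exp_P(s_\pm L)$. By \eqref{eq:outward}, $s_-\le-\delta'/2$ and $s_+\ge\delta'/2$. The Claim follows from Lemma \ref{lem:causal}(i).

Now let $P\in\Sigma_0$ lie over $B_{3/4}$. For $n\in\mathbb H_P$, let $a_*(n)\in n^\perp$ be the slope given by Proposition \ref{prop:local} in the chart $(P,n,\delta/\nu(n))$. The value $\tilde u(y)$ is determined by the unique intersection of a timelike curve with the closed set $\Sigma$, so it depends continuously on $n$ and $y$. Thus $a_*$ is a continuous vector field on $\mathbb H_P$. It has no zero, since a zero would give a flat chart centred at $P$.

Identify a closed geodesic ball about $T$ with $\overline{B_1}$ by rescaled normal coordinates. By Brouwer's theorem, the map $a_*/|a_*|:\overline{B_1}\to\partial B_1$ has a fixed point. Letting the radius of the ball tend to infinity, we find $n_j\in\mathbb H_P$ such that
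\[
\nu(n_j)\to\infty,\qquad a_*(n_j)=\lambda_j\,e(n_j),\quad\lambda_j>0 .
\]
By Proposition \ref{prop:local}(i), the inequalities \eqref{eq:outward} hold with $P_j=P$ and $\delta'=\sigma\delta$. We conclude by applying the Claim to a subsequence.

\medskip
\textbf{Step 3:} \emph{Theorem \ref{thm:W2q}(i) holds, and $\nabla u$ is Lipschitz on $\Nul\cap B_{3/4}$ with a constant depending only on $N$.}

By Step 2 and Lemma \ref{lem:causal}(ii), $u$ is differentiable everywhere, and $\Sigma_0$ is the graph over $\Nul$. At $P\in\Sigma_0$ the tangent plane contains exactly one null direction. So only one null geodesic of $\Sigma$ passes through $P$, and any null segment of $\Sigma$ ending at $P$ is part of it. The endpoints of a null segment of $\Sigma$ belong to $\Sigma_0$, because $\Sigma_0$ is closed. Hence these geodesics have no endpoints in $B_1\times\R$.

It follows that \eqref{eq:quad} holds at all $x_0,x_1\in\Nul\cap B_{3/4}$. Comparing the two expansions in the ball of radius $|x_0-x_1|/10$ about $x_0$ gives $|\nabla u(x_0)-\nabla u(x_1)|\le C|x_0-x_1|$.

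To prove that $\nabla u$ is continuous, it remains to consider points $P_j\in\Sigma_+$ converging to some $P\in\Sigma_0$ over $B_{3/4}$. We have $\nu(P_j)\to\infty$. Otherwise infinitely many of the flat charts \eqref{eq:restchart} would cover a ball of fixed radius about $P_j$, and hence would cover $P$. These charts satisfy \eqref{eq:outward}. By the Claim and Lemma \ref{lem:causal}(ii), every limit point $L$ of $n(P_j)/\nu(P_j)$ satisfies $L^\perp=T_P\Sigma$. Thus $T_{P_j}\Sigma\to T_P\Sigma$.

\medskip
\textbf{Step 4:} \emph{for $N<q\le\infty$, if the right-hand side below is finite, then $\nabla u$ and $v$ belong to $W^{1,q}(B_{1/2})$ and}
\begin{equation}\label{eq:glue}
|D^2u|_{q,B_{1/2}}+|\nabla v|_{q,B_{1/2}}\le C(N)\Big(1+\big|\,v\|\II\|\,\big|_{q,B_{1/2}\setminus\Nul}\Big).
\end{equation}

Let $w$ be $v$ or a component of $\nabla u$. By Step 3, $w$ is continuous, and on $\Nul\cap B_{3/4}$ it agrees with a function $\bar w$ on $\R^N$ with Lipschitz constant $C(N)$. For $s>0$, the function
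\[
(w-\bar w-s)_+-(\bar w-w-s)_+
\]
vanishes near $\Nul\cap B_{3/4}$, so it is weakly differentiable in $B_{1/2}$. By \eqref{eq:D2u}, the $L^q$ norm of its gradient is bounded by the right-hand side of \eqref{eq:glue}. Now let $s\to0$.

\medskip
\textbf{Conclusion.} Under the assumptions of Theorem \ref{thm:C11}, we have $|H|\le C\Lambda\nu$ in the viscosity sense. We apply the previous steps with $p=N/(1-\alpha)$ and $\Lambda_0=C\Lambda$. Let $P\in\Sigma_+$ lie over $B_{1/2}$, and let $r$ be the radius of the flat chart \eqref{eq:restchart}. In this chart $\tilde u$ is bounded in $C^{1,\alpha}(B_1)$, and
\[
\A_1(y,\nabla\tilde u):D^2\tilde u=-b_1(y,\nabla\tilde u)-r\,h-g(Z,D\Psi\,\tilde n)\qquad\text{a.e. in }B_1 .
\]
Here $\tilde n$ is the unit normal for $\tilde g$, and $h$, $Z$, $g$ are evaluated at $\Psi(y,\tilde u(y))$. We have $r\le C/\Lambda$ and, by Lemma \ref{lem:chart}(i), $|D\Psi|+|D^2\Psi|\le C/\Lambda$. So the coefficients and the right-hand side are bounded in $C^{0,\alpha}(B_1)$ by a constant depending only on $N$ and $\alpha$.

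Schauder theory \cite[Theorems 9.19 and 6.2]{GT} gives $\tilde u\in C^{2,\alpha}_{\rm loc}$ and $|D^2\tilde u(0)|\le C$. Scaling back,
\[
\|\II\|(P)\le C/r\le C\Lambda\,\nu(P).
\]
Step 4 with $q=\infty$ completes the proof.
\end{proof}

\section{$W^{2,q}$ regularity up to the light cone}\label{sec:W2q}

\begin{proof}[Proof of Theorem \ref{thm:W2q}(ii)]
Steps 1--3 of Section \ref{sec:C11} hold for every $p>N$. So $u\in C^1(B_1)$, and $u\in W^{2,q}_{\rm loc}(B_1\setminus\Nul)$. From now on we take $p=\frac{N+q}2$ in the definition of flat charts, with $\eps$ and then $c_1$ small in terms of $N$ and $q$. All constants depend only on $N$ and $q$.

On $\Sigma_+$ set
\[
k:=f\nu,\qquad d\mu:=\nu^{1-q}\,dA\simeq v^q\,dx ,
\]
and let $\Sigma_+^s$ be the part of $\Sigma_+$ over $B_s$. By \eqref{eq:glue}, it suffices to prove that
\begin{equation}\label{eq:goal}
\int_{\Sigma_+^{1/2}}\|\II\|^q\,d\mu\le C+C\int_{\Sigma_+}k^q\,d\mu .
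\end{equation}

Let $\dist_\Sigma$ and $\Ball(P,s)$ denote the distance and the open balls of the induced metric on $\Sigma_+$. The \emph{core} of a flat chart is the part of $\Sigma$ corresponding to $|y|<\frac12$. Define
\[
R(P):=\sup\big\{\dist_\Sigma(P,\Sigma_+\setminus D):\ D\text{ is the core of a flat chart}\big\}.
\]
The function $R$ is finite and $1$-Lipschitz for $\dist_\Sigma$. It is positive on $\Sigma_+^{3/4}$, because the charts \eqref{eq:restchart} are flat.

If $s<R(P)$, then $\Ball(P,s)$ lies in the core of a flat chart of radius $r\ge s$. In the coordinates $ry$, lengths on $\Sigma$ differ from Euclidean lengths by at most one per cent. Consequently $\Ball(P,s)$ has area $\simeq s^N$, it has Euclidean diameter less than $\frac1{100}$, and $\nu\simeq\nu(P)$ on it.

\medskip
\textbf{Step 1:} \emph{we have}
\begin{equation}\label{eq:step1}
\int_{\Sigma_+^{1/2}}\|\II\|^q\,d\mu\le C\int_{\Sigma_+^{3/4}}\big(k^q+R^{-q}\big)\,d\mu .
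\end{equation}

Let $P\in\Sigma_+^{5/8}$, and take a flat chart of radius $r\ge R(P)/2$ whose core contains $\Ball(P,R(P)/2)$. The function $\hat u=r\tilde u(\cdot/r)$ satisfies
\[
|\nabla\hat u|\le\eps,\qquad|\A:D^2\hat u|\le k+C/r\quad\text{a.e.},\qquad\text{where }|\A-\mathbb I|\le C\eps .
\]
Subtract from $\hat u$ its value at $P$. Multiply by a cutoff which equals $1$ on the coordinate ball of radius $R(P)/7$ about $P$ and is supported in the ball of radius $R(P)/3$. If $\eps$ is small, the Calder\'on-Zygmund inequality for the Laplacian and \eqref{eq:II} give
\begin{equation}\label{eq:CZ}
\int_{\Ball(P,R(P)/8)}\|\II\|^q\,dA\le C\int_{\Ball(P,R(P)/2)}\big(k^q+R(P)^{-q}\big)\,dA .
\end{equation}

We multiply \eqref{eq:CZ} by $R(P)^{-N}$, integrate over $P\in\Sigma_+^{5/8}$ with respect to $\mu$, and use Fubini's theorem. On the left, a point $Q\in\Sigma_+^{1/2}$ belongs to $\Ball(P,R(P)/8)$ for all $P\in\Ball(Q,R(Q)/10)$. On the right, $Q\in\Ball(P,R(P)/2)$ implies $Q\in\Sigma_+^{3/4}$ and $P\in\Ball(Q,R(Q))$. In both cases $R(P)\simeq R(Q)$ and $\nu(P)\simeq\nu(Q)$. This proves \eqref{eq:step1}.

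\medskip
\textbf{Step 2:} \emph{a lower bound for $R$.}

Let $P\in\Sigma_+^{3/4}$ and $r\nu(P)\le c_1$. Let $G(P,r)$ be the set of points of $\Sigma_+$ in the chart $(P,n(P),r)$ at which the normal has relative tilt at most $2M$. By Lemma \ref{lem:chart}, this set has area at most $Cr^N$, and $C^{-1}\nu(P)\le\nu\le C\nu(P)$ on it. We claim that there is $c_3>0$ such that
\begin{equation}\label{eq:small}
r^{p-N}\int_{G(P,r)}k^p\,dA\le c_3
\end{equation}
implies that the chart $(P,n(P),\sigma r/2)$ is flat. In that case $R(P)\ge\sigma r/5$.

Since $\Sigma$ is of class $C^1$, a test hypersurface has the same normal as $\Sigma$ at the contact point. Let $\chi:\R\to[0,1]$ be continuous, with $\chi=1$ on $(-\infty,M]$ and $\chi=0$ on $[2M,\infty)$. The inequalities in $(H_M)$ then hold with $F=rk\,\chi(\tilde\nu)$, which extends continuously by zero to the null points. On $G(P,r)$ we have $dy\le Cr^{-N}dA$. So $|F|_{p,B_1}^p$ is bounded by a constant times the left-hand side of \eqref{eq:small}. The claim follows from Proposition \ref{prop:local}(ii).

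\medskip
\textbf{Step 3:} \emph{we have}
\begin{equation}\label{eq:step3}
\int_{\Sigma_+^{3/4}}R^{-q}\,d\mu\le C+C\int_{\Sigma_+}k^q\,d\mu .
\end{equation}

Fix $P\in\Sigma_+^{3/4}$. Since $f$ is locally bounded, \eqref{eq:small} holds for all small $r$. Let $r\in2^{\mathbb Z}$ be the largest number which satisfies $r\nu(P)\le c_1$ and \eqref{eq:small}, and put $s=2r$. Either $s\nu(P)>c_1$, or \eqref{eq:small} fails at the scale $s$. In the second case, the area bound for $G(P,s)$ gives
\[
s^{p-N}\int_{G(P,s)\cap\{k>c_4/s\}}k^p\,dA\ge\frac{c_3}2
\]
for a small constant $c_4>0$. Set $G(P,s)=\emptyset$ when $s\nu(P)>c_1$. In both cases, Step 2 yields
\begin{equation}\label{eq:pointwise}
R(P)^{-q}\le C\nu(P)^q+C\sum_{s\in2^{\mathbb Z}}s^{p-q-N}\int_{G(P,s)\cap\{k>c_4/s\}}k^p\,dA .
\end{equation}

Suppose that $Q\in G(P,s)$. By Lemma \ref{lem:chart}(ii), the tilts $\nu(P)$ and $\nu(Q)$ are comparable, and $P$ lies in the chart $(Q,n(Q),Cs)$. Lemma \ref{lem:chart} applies to this chart if $c_1$ is small. Hence, for fixed $Q$ and $s$, the set of such points $P$ has area at most $Cs^N$.

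We now integrate \eqref{eq:pointwise} with respect to $\mu$. Since $\nu^q\,d\mu\simeq dx$ and $p<q$, Fubini's theorem gives
\[
\int_{\Sigma_+^{3/4}}R^{-q}\,d\mu\le C+C\int_{\Sigma_+}k^p\sum_{s\in2^{\mathbb Z},\ s>c_4/k}s^{p-q}\,d\mu\le C+C\int_{\Sigma_+}k^q\,d\mu .
\]
This is \eqref{eq:step3}. Together with \eqref{eq:step1}, it proves \eqref{eq:goal}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:var}]
Fix a point of the hypersurface and choose coordinates in which $g=\eta$ at that point. After a dilation, the metric agrees with a normalized one in a large ball. As in Lemma \ref{lem:chart}(iii), the hypersurface is then a weakly spacelike graph over $B_1$. By Lemma \ref{lem:var} and $\nu\ge\frac12$, it satisfies $|H|\le f\nu$ in the viscosity sense with a constant $f$. If $h$ is continuous, it is a viscosity solution of $H=h$. Now apply Theorems \ref{thm:W2q} and \ref{thm:C11}.
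\end{proof}

\section{Hessian estimates for the Born-Infeld equation}\label{sec:BI}

\begin{proof}[Proof of Theorem \ref{thm:BI}]
By scaling, we may assume that $B_R(x_0)=B_1$. The last two assertions follow from Lemma \ref{lem:var} and Theorem \ref{thm:C11}.

For $\rho\in L^q(B_1)$, take $\rho_j\in C^\infty(\overline{B_1})$ converging to $\rho$ in $L^q(B_1)$. Let $u_j$ minimize the energy with datum $\rho_j$ among the $1$-Lipschitz functions equal to $u$ on $\partial B_1$. By lower semicontinuity, every uniform limit point of $(u_j)$ is a minimizer for $\rho$. By strict convexity it equals $u$, so $u_j\to u$ uniformly.

By Lemma \ref{lem:var} and Theorem \ref{thm:C11}, $u_j$ is a $C^1$ viscosity solution of $H=\rho_j$. It therefore satisfies $|H|\le f_j\nu$ with the continuous function $f_j=v_j|\rho_j|$. Theorem \ref{thm:W2q} shows that $(u_j)$ is bounded in $W^{2,q}_{\rm loc}(B_1)$. Hence $u_j\to u$ in $C^1_{\rm loc}(B_1)$ and $v_j\rho_j\to v\rho$ in $L^q(B_1)$. Passing to the limit in \eqref{eq:W2q} gives \eqref{eq:BIest}.

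Suppose now that $v(0)=0$, so that $v_j(0)\to0$. We show that $0$ is an interior point of a light segment of $u$. If $v_j(0)=0$ for infinitely many $j$, the corresponding light rays cross $B_1$, and we pass to the limit. Otherwise we use the criterion \eqref{eq:small} at $P_j=(0,u_j(0))$, with $k=|\rho_j|$. Since $dA\le dx$, H\"older's inequality gives
\[
r^{p-N}\int_{G(P_j,r)}|\rho_j|^p\,dA\le C\big(r^{1-N/q}\,|\rho_j|_{q,B_1}\big)^p .
\]
Thus the charts $(P_j,n(P_j),\delta'/\nu(P_j))$ are flat for some $\delta'>0$ independent of $j$. The proof of the Claim in Section \ref{sec:C11} applies unchanged to uniformly convergent graphs, and it gives the required segment.

Finally, $v$ vanishes at the endpoints of any light segment, because $u\in C^1$. So light rays cannot end in $\Omega$.
\end{proof}

We close with the example showing that Theorem \ref{thm:C11} is optimal. It consists of two pieces of the classical Scherk-type maximal surface $\cos t=\cos x_1\cos x_2$, which contains a light line; see for instance \cite{F}.

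\begin{example}\label{ex}
In $\Omega=(0,\frac\pi2)\times(-1,1)^{N-1}$ define
\[
u(x)=\begin{cases}\arccos(\cos x_1\cos x_2)&\text{if }x_2\ge0,\\ \arcsin(\sin x_1\cos x_2)&\text{if }x_2\le0.\end{cases}
\]
Both formulas give $u=x_1$ on $\{x_2=0\}$. For $x_2>0$, a direct computation gives
\[
v=\frac{\sin x_1\sin x_2}{\sin u},\qquad\frac{\nabla u}v=(\cot x_2,\cot x_1,0,\dots,0).
\]
So $u$ is a spacelike solution of \eqref{eq:BI} with $\rho=0$ there. The same is true for $x_2<0$, by the symmetry $(x_1,x_2,t)\mapsto(\frac\pi2-x_1,-x_2,\frac\pi2-t)$.

The function $u$ maximizes the area. Indeed, let $\psi$ be weakly spacelike, with $\psi-u$ compactly supported in $\Omega$. The light rays of $u$ cross $\Omega$, so $\psi=u$ on $\{x_2=0\}$. For $s>0$, the function
\[
\psi_s=u+(\psi-u-s)_+-(u-\psi-s)_+
\]
is weakly spacelike, and it differs from $u$ only in a compact subset of $\Omega\setminus\{x_2=0\}$. By concavity and the equation, its area does not exceed that of $u$. Letting $s\to0$, the same holds for $\psi$.

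On the other hand, $u_{22}\to\cot x_1$ as $x_2\to0^+$, while $u_{22}\to-\tan x_1$ as $x_2\to0^-$. Moreover $v/|x_2|\to1$ as $x_2\to0$. Thus $u\notin C^2$ and $v\notin C^1$. Since $\II_{22}=\nu u_{22}$, the quantity $\|\II\|/\nu$ is bounded away from zero near each point of $\{x_2=0\}$. The power of $\nu$ in \eqref{eq:C11} therefore cannot be lowered.
\end{example}

\end{document}
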